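\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Oe}{\Omega_\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Interior and boundary concentration]{Interior and boundary concentration\\ for the positive solutions of the nonlocal\\ Schr\"odinger equation with Dirichlet datum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study all the positive solutions of the subcritical equation
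$$\eps^{2s}(-\Delta)^sU+U=U^p$$
in a smooth bounded domain $\Omega\subset\R^n$, with $U=0$ outside $\Omega$. With no bound on the energy, we prove that as $\eps\to0$ they either have a single interior peak, located at a critical point of an explicit potential, or concentrate on a set that contains at least two boundary points. The second alternative never occurs in star-shaped domains, and in convex domains the positive solution is unique. By contrast, every noncontractible domain carries solutions with any prescribed number $k\ge2$ of peaks. These peaks converge to constrained critical points of a Riesz energy, and at least two of them lie at distance of order $\eps^{2s/(n+4s+1)}$ from the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Let $s\in(0,1)$, $n>2s$ and $1<p<\frac{n+2s}{n-2s}$. Let $\Omega\subset\R^n$ be a smooth, bounded, connected open set, with outer normal $\nu$. This paper concerns the problem
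\begin{equation}\label{EQ}
\begin{cases}
\eps^{2s}(-\Delta)^sU+U=U^p,\quad U>0&\text{in }\Omega,\\
U=0&\text{in }\R^n\setminus\Omega,
\end{cases}
\end{equation}
for small $\eps>0$. Here
$$(-\Delta)^sU(x)=c_{n,s}\,\mathrm{P.V.}\int_{\R^n}\frac{U(x)-U(y)}{|x-y|^{n+2s}}\,dy$$
is the operator with symbol $|\zeta|^{2s}$. Solutions are taken in the space $H^s_0(\Omega)$ of the functions in $H^s(\R^n)$ that vanish outside $\Omega$. They are bounded, because $p$ is subcritical.

Let $w$ be the radial least energy solution of
\begin{equation}\label{EQw}
(-\Delta)^sw+w=w^p,\qquad w>0,\qquad w\in H^s(\R^n),
\end{equation}
see \cite{FL,FLS}. D\'avila, del Pino, Dipierro and Valdinoci \cite[Theorem 1.1]{DDDV} constructed one solution $U_\eps$ of \eqref{EQ} such that
\begin{equation}\label{one}
\Big|U_\eps(x)-w\Big(\frac{x-q_\eps}{\eps}\Big)\Big|\le C\eps^{n+2s},
\end{equation}
where $q_\eps$ stays away from $\partial\Omega$. Our aim is to determine when \emph{every} solution has this form, and to find the solutions that do not. The answers involve the functions
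$$\cV(q):=\int_{\R^n\setminus\Omega}\frac{dz}{|z-q|^{2n+4s}},\qquad
\cE(q_1,\dots,q_k):=\sum_{i<l}\frac1{|q_i-q_l|^{n+2s}}.$$

Fix $\eta:=(2p)^{-1/(p-1)}$. For any solutions $U_\eps$, the compact sets $\{U_\eps\ge\eta\}$ are nonempty. Hence, along a subsequence $\eps\to0$, they converge in the Hausdorff distance to a compact set $K\subset\overline\Omega$, which we call the \emph{concentration set}. Our first result assumes nothing on the energy or on the Morse index.

\begin{thm}\label{TH1}
Let $U_\eps$, $\eps\to0$, be a sequence of solutions of \eqref{EQ} with concentration set $K$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $K=\{q\}$ with $q\in\Omega$ and $\nabla\cV(q)=0$, and \eqref{one} holds for some $q_\eps\to q$.
\item[(ii)] Whenever $K\subset\overline{B_r(z)}$ and $q\in K\cap\partial B_r(z)$, with $r>0$, we have $q\in\partial\Omega$ and $\nu(q)\cdot(q-z)\le0$. In particular, $K$ contains at least two points of $\partial\Omega$.
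\end{enumerate}
\end{thm}

The second alternative is excluded by the following geometric condition:
\begin{equation}\label{H}
\text{there is a convex function $\Phi\in C^2(\R^n)$ with $\nabla\Phi\cdot\nu>0$ on $\partial\Omega$.}
\end{equation}

\begin{thm}\label{TH2}
Let $\Omega$ be star-shaped or, more generally, satisfy \eqref{H}. Then alternative {\rm(i)} always holds. If in addition the critical points of $\cV$ are nondegenerate, then for small $\eps$ problem \eqref{EQ} has exactly as many solutions as $\cV$ has critical points, and they are all nondegenerate.

In particular, if $\Omega$ is convex, then \eqref{EQ} has exactly one solution for small $\eps$.
\end{thm}

We now describe solutions of the second kind. We say that $U_\eps$ \emph{has $k$ peaks}, at $q_{1,\eps},\dots,q_{k,\eps}\in\Omega$, if
\begin{equation}\label{kpeak}
\Big\|U_\eps-\sum_{i=1}^kw\Big(\frac{\cdot-q_{i,\eps}}{\eps}\Big)\Big\|_{L^\infty(\R^n)}\to0
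\quad\text{and}\quad\frac{|q_{i,\eps}-q_{l,\eps}|}{\eps}\to\infty\ \text{ for }i\ne l.
\end{equation}
A configuration $q=(q_1,\dots,q_k)$ of $k\ge2$ distinct points of $\overline\Omega$ is an \emph{equilibrium} if
$$\nabla_{q_i}\cE(q)=0\ \text{ when }q_i\in\Omega,\qquad
\nabla_{q_i}\cE(q)=\lambda_i\,\nu(q_i)\ \text{ with }\lambda_i\ge0\ \text{ when }q_i\in\partial\Omega.$$
We put $\lambda_i:=0$ in the first case. Since $\nabla_{q_i}\cE\ne0$ at every vertex of the convex hull of the configuration, at least two of the $\lambda_i$ are positive. An equilibrium is \emph{nondegenerate} if $\lambda_i>0$ whenever $q_i\in\partial\Omega$, and $q$ is a nondegenerate critical point of $\cE$ when these points are constrained to $\partial\Omega$ and the others are free.

\begin{thm}\label{TH3}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] Any sequence of solutions with $\int U_\eps^{p+1}\le C\eps^n$ has a subsequence with $k$ peaks, for some $k\ge1$.
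\item[(b)] If $U_\eps$ has $k\ge2$ peaks, then along a subsequence $(q_{1,\eps},\dots,q_{k,\eps})$ converges to an equilibrium, and
\begin{equation}\label{rate}
\frac{\beta\,\eps^{2s}}{\dist(q_{i,\eps},\partial\Omega)^{n+4s+1}}\to\lambda_i,\qquad\text{where }\
\beta:=\frac{c_{n,s}}2\int_{\R^{n-1}}\frac{dy}{(1+|y|^2)^{n+2s}}.
\end{equation}
\item[(c)] Conversely, every nondegenerate equilibrium is the limit of the peaks of a family of solutions, defined for all small $\eps$.
\end{enumerate}
\end{thm}

\begin{thm}\label{TH4}
If $\Omega$ is not contractible, then for every $k\ge2$ problem \eqref{EQ} has a family of solutions with $k$ peaks, defined for all small $\eps$. In particular, the number of solutions tends to infinity as $\eps\to0$.
\end{thm}

Condition \eqref{H} cannot be weakened to contractibility. Indeed, in a horseshoe whose two positively curved tips face each other, the closest points of the tips form a nondegenerate equilibrium. We do not characterize the contractible domains in which (ii) occurs. Nor do we describe the solutions with $\eps^{-n}\int U_\eps^{p+1}\to\infty$ beyond what (ii) says.

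\medskip
The mechanism behind these results is the following. Let $m:=\int_{\R^n}w$ and $\gamma:=c_{n,s}m$. At main order, and up to an additive constant, the rescaled energy of $k$ peaks is
$$\frac{\gamma^2}2\,\eps^{n+4s}\sum_{i}\cV(q_i)-m\gamma\,\eps^{n+2s}\,\cE(q_1,\dots,q_k).$$
So the attraction between peaks exceeds the repulsion from the boundary by a factor $\eps^{-2s}$, except in a thin layer along $\partial\Omega$, which acts as a rigid obstacle. This expansion is not available for an arbitrary solution. To prove Theorem \ref{TH1} we detect the same factor by moving planes. The reflected domain is not contained in $\Omega$, and this produces an error. We show that the error is absorbed by the nonlocal contribution of the part of $\{U_\eps\ge\eta\}$ lying behind the plane, unless that part is only a fraction $O(\eps^{2s})$ of the whole set.

\medskip
For $s=1$, the least energy solutions concentrate at points of maximal distance from the boundary, by Ni and Wei \cite{NW}. Dancer and Yan found solutions with several peaks at critical sets of the distance function \cite{DY2} and in domains with nontrivial topology \cite{DY1}. Dancer, Hillman and Pistoia \cite{DHP} treated noncontractible domains through deformations onto the fat diagonal, and we borrow this idea for Theorem \ref{TH4}. Theorem \ref{TH1} shows that the solutions of \cite{DY2}, whose peaks all stay in the interior, have no counterpart for $s<1$.

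\medskip
For $s<1$, the closest work is \cite{DDDV}, where the order $\eps^{n+4s}$ of the boundary effect was discovered. Solutions with several peaks driven by a nonconstant potential were built by D\'avila, del Pino and Wei \cite{DDW} in $\R^n$ and by Medina and Wu \cite{MW} in bounded domains. The latter paper lists the location of the point in \eqref{one} as an open problem. Dieb, Ianni and Salda\~na \cite{DIS} proved uniqueness of the least energy solution, for small $\eps$, in balls and in some other symmetric domains. Our reduction follows the scheme of \cite{DDW,DDDV}. Our moving plane argument starts from the maximum principle for antisymmetric functions of \cite{JW,CLL}; the use of the kernel to turn the measure of an asymmetry into a pointwise gain appears, for the nonlocal mean curvature, in \cite{CFMN}.

\medskip
In Sections \ref{S:decay} and \ref{S:reg} we collect decay and regularity estimates. Section \ref{S:mp} contains the moving plane argument, and Section \ref{S:LS} the finite dimensional reduction. The theorems are proved in Sections \ref{S:12} and \ref{S:34}. Since our solutions need not have least energy, we must know that \eqref{EQw} has no solutions other than the translates of $w$. This auxiliary fact is proved in the appendix.

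\section{Decay of the fundamental solution and of the ground state}\label{S:decay}

Throughout the paper,
$$N:=n+2s,\qquad \jp x:=1+|x|,\qquad A:=(-\Delta)^s+1,\qquad \delta(q):=\dist(q,\partial\Omega).$$
The positive constants $c$, $C$ do not depend on $\eps\le1$ or on the solution considered.

Let $\Gamma$ be the fundamental solution of $A$. The Stieltjes representation of $(1+\lambda^s)^{-1}$ gives
$$\Gamma(x)=\int_0^\infty\frac{e^{-|x|^2/4t}}{(4\pi t)^{n/2}}\,\vartheta(t)\,dt,\qquad
\vartheta(t)=\frac{\sin\pi s}{\pi}\int_0^\infty\frac{\tau^se^{-t\tau}\,d\tau}{1+2\tau^s\cos\pi s+\tau^{2s}}.$$
We have $0<\vartheta(t)\le C\min\{t^{s-1},t^{-1-s}\}$. As $t\to\infty$, $t^{1+s}\vartheta(t)$ tends to the constant $a_s$ for which $\lambda^s=a_s\int_0^\infty(1-e^{-t\lambda})t^{-1-s}dt$. Hence $\Gamma$ is positive and radial, $\Gamma'<0$, $\int\Gamma=1$, and
\begin{equation}\label{Gamma}
\begin{gathered}
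|D^j\Gamma(x)|\le C_j\min\{|x|^{2s-n-j},|x|^{-N-j}\},\\
t^N\Gamma(tx)\to c_{n,s}|x|^{-N}\ \text{ in }C^\infty_{\rm loc}(\R^n\setminus\{0\})\ \text{ as }t\to\infty.
\end{gathered}
\end{equation}

We use two results of \cite{FLS}. By Proposition 3.1 there, every solution of \eqref{EQw} is, after a translation, radial, strictly decreasing, smooth and comparable to $\jp x^{-N}$. By Theorem 3 there, the kernel of $A-pw^{p-1}$ in $L^2(\R^n)$ is spanned by $\partial_1w,\dots,\partial_nw$.

\begin{lem}\label{L:w}
If $v$ is a radial solution of \eqref{EQw}, then $\int v^p=\int v$ and
$$t^Nv(tx)\to c_{n,s}\Big(\int v\Big)|x|^{-N}\quad\text{in }C^1_{\rm loc}(\R^n\setminus\{0\})\text{ as }t\to\infty.$$
In particular $|\nabla w|\le C\jp x^{-N-1}$.
\end{lem}

\begin{proof}
We have $v=\Gamma*v^p$, which gives the first claim. Let $|x|=t$ be large, and let $\chi$ be a standard cutoff, equal to $1$ in $B_{t/4}$ and supported in $B_{t/2}$. By \eqref{Gamma} and dominated convergence, $\Gamma*(\chi v^p)$ and its gradient have the stated behavior at $x$. The remainder $\Gamma*((1-\chi)v^p)$ is $O(t^{-pN})$, and its gradient is at most
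$$Ct^{-pN-1}+Ct^{-(p-1)N}\sup_{|y|\ge t/4}|\nabla v(y)|.$$
Starting from $\nabla v\in L^\infty$, finitely many iterations give $|\nabla v|\le C\jp x^{-N-1}$. The last display is then $O(t^{-pN-1})$.
\end{proof}

We also record two properties of $\cV$.

\begin{lem}\label{L:V}
As $q\in\Omega$ tends to $\bar q\in\partial\Omega$,
$$\tfrac12c_{n,s}\,\delta(q)^{n+4s+1}\,\nabla\cV(q)\to\beta\,\nu(\bar q).$$
If $\Omega$ is convex, then $D^2\cV$ is positive definite in $\Omega$.
\end{lem}

\begin{proof}
The divergence theorem gives $\nabla\cV(q)=\int_{\partial\Omega}|z-q|^{-2N}\nu(z)\,d\sigma$, and the limit follows on dilating by $1/\delta(q)$. (For $n=1$ the integral in $\beta$ is $1$.)

If $\Omega$ is convex, let $r(q,e)$ be the distance from $q$ to $\partial\Omega$ in the direction $e$. Then
$$\cV(q)=\frac1{n+4s}\int_{S^{n-1}}r(q,e)^{-n-4s}\,de.$$
The function $r$ is smooth and concave in $q$, so $D^2\cV\ge\int r^{-n-4s-2}\,\nabla_qr\otimes\nabla_qr\,de$. The vector $\nabla_qr$ is a nonzero multiple of the normal at $q+re$, and these normals span $\R^n$.
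\end{proof}

\section{Some regularity estimates}\label{S:reg}

Let $\Oe:=\eps^{-1}\Omega$, $\Oe^c:=\R^n\setminus\Oe$ and $d(x):=\dist(x,\partial\Oe)$. For $u(x):=U(\eps x)$, problem \eqref{EQ} reads
\begin{equation}\label{EQe}
Au=u^p,\quad u>0\ \text{ in }\Oe,\qquad u=0\ \text{ in }\Oe^c.
\end{equation}
Since $\Omega$ is smooth, $\int_{B_r(x)}d^{-s}\le Cr^{n-s}$ for every ball. Summing over dyadic annuli, for $\xi\in\Oe$ and $\mu>n$ we get
\begin{equation}\label{dyadic}
\int_{\Oe^c}|z-\xi|^{-\mu}\,d(z)^{-s}\,dz\le C\,d(\xi)^{n-\mu-s}.
\end{equation}

Let $\Gamma_*$ be the fundamental solution of $(-\Delta)^s+\frac12$, which is a rescaling of $\Gamma$. If $\omega=\sum_{i=1}^k\jp{x-\xi_i}^{-\mu}$ with $0\le\mu\le N$, then $\Gamma_**\omega$ is comparable to $\omega$. So the comparison principle gives, for $v\in H^s(\R^n)\cap L^\infty(\R^n)$ and $0\le a(x)\le\frac12$,
\begin{equation}\label{comp}
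|Av-av|\le\omega\text{ in }\Oe\ \text{ and }\ |v|\le\omega\text{ in }\Oe^c\quad\Longrightarrow\quad|v|\le C\omega.
\end{equation}

We use the boundary regularity of \cite{RS1} in its local form, see \cite[Section 2.6]{FR}: for bounded $v\in H^s_0(\Oe)$ and $x\in\R^n$,
\begin{equation}\label{Cs}
\|v\|_{C^s(B_1(x))}\le C\Big(\|Av\|_{L^\infty(\Oe\cap B_3(x))}+\|v\|_{L^\infty(B_3(x))}+\int_{\R^n}\frac{|v(y)|\,dy}{\jp{x-y}^N}\Big).
\end{equation}
The constant is uniform in $\eps\le1$. In particular, for $\omega$ as above and $v\in H^s_0(\Oe)$,
\begin{equation}\label{ds}
|v|+|Av|\le\omega\text{ in }\Oe\quad\Longrightarrow\quad|v|\le C\omega\min\{1,d^s\}.
\end{equation}

The next lemma replaces the exterior condition by a source term.

\begin{lem}\label{L:g}
Let $v\in H^s_0(\Oe)$ solve $Av=f\in L^\infty(\Oe)$ in $\Oe$. Then
$$v=\Gamma*(f\one_{\Oe}-g),\qquad\text{where}\quad g(z):=c_{n,s}\one_{\Oe^c}(z)\int_{\Oe}\frac{v(y)}{|z-y|^N}\,dy.$$
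\end{lem}

\begin{proof}
Here $\eps$ is fixed. Since $v\in C^s(\R^n)$, we have $g=O(d^{-s})$, and $g\in L^1(\R^n)$. The identity $Av=f\one_{\Oe}-g$ holds away from $\partial\Oe$. If $v_t$ is the mollification of $v$ at scale $t$, then $Av_t=O(t^{-s})$, again because $v\in C^s$. So the integral of $|Av_t|$ over the $t$-neighborhood of $\partial\Oe$ is $O(t^{1-s})$. Letting $t\to0$, the identity holds in the sense of distributions in $\R^n$.
\end{proof}

To a solution $u$ of \eqref{EQe} we associate the compact set
$$S:=\{u\ge\eta\}.$$
Outside $S$ we have $pu^{p-1}\le\frac12$.

\begin{lem}\label{L:bound}
Every solution of \eqref{EQe} satisfies $\max u\ge1$, $\|u\|_{C^s(\R^n)}\le C$ and
\begin{equation}\label{uS}
u\le C\,\Gamma_**\one_S.
\end{equation}
In particular $u(x)\le C\min\{\dist(x,S)^{-2s},\,|S|\dist(x,S)^{-N}\}$.
\end{lem}

\begin{proof}
At a maximum point $(-\Delta)^su\ge0$, so $\max u\ge1$. The upper bound is the usual blow-up argument. Suppose $M_j=\max u_j=u_j(x_j)\to\infty$. The functions $M_j^{-1}u_j(x_j+M_j^{-(p-1)/2s}x)$ are uniformly $C^s$ by \eqref{Cs}. A subsequence converges to a bounded $v\ge0$, with $v(0)=1$, that solves $(-\Delta)^sv=v^p$ either in $\R^n$, or in a half-space outside which it vanishes. For subcritical $p$ there is no such $v$, by \cite{CLL} and \cite{FW1} respectively. So $u\le C$, and \eqref{Cs} gives the H\"older bound. Finally $((-\Delta)^s+\frac12)u\le C\one_S$ in $\Oe$, and \eqref{uS} follows by comparison.
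\end{proof}

\begin{lem}\label{L:mono}
Let $u_j$ be solutions of \eqref{EQe}, with $\eps=\eps_j$, composed with rigid motions. Suppose that $u_j\to u$ locally uniformly, that $u$ is nonincreasing in $x_1$, and that $u(te_1)\to0$ as $t\to+\infty$. Then $u(0)=0$.
\end{lem}

\begin{proof}
Suppose $u(0)>0$. In $O:=\{u>0\}$ the function $u$ is smooth and $Au=u^p$. The function $f(x):=u(x-e_1)-u(x)$ is nonnegative and not identically zero. By convexity, $Af\ge pu^{p-1}f$ in $O$, and so $f>0$ in $O$. Let $\|\cdot\|^2$ be the quadratic form of $A$. Picone's inequality gives
\begin{equation}\label{stable}
\|\varphi\|^2\ge\int\frac{Af}{f}\varphi^2\ge p\int u^{p-1}\varphi^2
\end{equation}
for every Lipschitz $\varphi$ with compact support in $O$.

Let $0\le\chi\in C_c^\infty(\R^n)$. Testing the equation of $u_j$ with $u_j\chi^2$ and using Fatou's lemma,
$$\|u\chi\|^2\le\int u^{p+1}\chi^2+\mathcal C,\qquad
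\mathcal C:=\frac{c_{n,s}}2\iint u(x)u(y)\frac{(\chi(x)-\chi(y))^2}{|x-y|^N}\,dx\,dy.$$
On the other hand, \eqref{stable} with $\varphi=(u\chi-t)_+$ and $t\to0^+$ gives $p\int u^{p+1}\chi^2\le\|u\chi\|^2$. Hence $\int u^2\chi^2\le\|u\chi\|^2\le\frac p{p-1}\mathcal C$. Taking for $\chi$ a standard cutoff of $B_T(z)$, we obtain
$$\int_{B_T(z)}u^2\le CT^{-2s}\int u^2(x)\,\jp{(x-z)/T}^{-N}dx\le CT^{-2s}\sup_{z'}\int_{B_T(z')}u^2.$$
For $T$ large, the supremum over $z$ gives $u\equiv0$, a contradiction.
\end{proof}

\section{Moving planes and estimates on the concentration set}\label{S:mp}

The following estimate is the main step in the proof of Theorem \ref{TH1}.

\begin{pro}\label{P:mp}
For every $\theta\in(0,1)$ there are $L_0,C_0,\eps_0>0$ with the following property. Let $u$ solve \eqref{EQe} with $\eps<\eps_0$. Suppose that
$$S\subset\overline{B_r(z)},\qquad r\le\frac1{\theta\eps},\qquad x_0\in S\cap\partial B_r(z),$$
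and that the vector $e:=(x_0-z)/r$ satisfies $\nu\cdot e>0$ on the (possibly empty) set $\partial\Oe\cap B_{2\theta/\eps}(x_0)$. Then
$$\big|\{x\in S:\ (x-x_0)\cdot e\le-L_0\}\big|\le C_0\,\eps^{2s}|S|.$$
\end{pro}

\begin{proof}
We take $x_0=0$ and $e=e_1$, so that
\begin{equation}\label{parab}
|y|^2\le-2ry_1\qquad\text{for }y\in S.
\end{equation}
Write $\varrho:=\theta/\eps$, $\Sigma:=\{x_1>0\}$ and $x^*:=(-x_1,x_2,\dots,x_n)$. By Lemma \ref{L:bound}, $u\le Cx_1^{-2s}$ in $\Sigma$. Let $L$ be any number so large that this bound gives $u\le\eta/2$ in $\{x_1\ge L\}$. Suppose that
\begin{equation}\label{contra}
S':=S\cap\{x_1\le-3L\}\quad\text{satisfies}\quad|S'|>C_0\eps^{2s}|S|.
\end{equation}
In Steps 1--3, $\eps$ is small depending on $L$, but the constants do not depend on $L$.

\smallskip
\emph{Step 1: a barrier.} Let $b_0$ be the $s$-harmonic function in $B_1$ which equals $\operatorname{sign}x_1$ outside $B_1$. By the Poisson formula it is odd in $x_1$, smooth in $B_1$, and continuous and nonnegative in $\Sigma$. Take a radial $\chi\in C^\infty_c(B_1)$ with $0\le\chi\le1$ and $\chi=1$ in $B_{1/2}$. Put $b_1(x):=x_1\chi(x/2)$ and
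$$b(x):=\big[(1-\chi)b_0+C_1\varrho^{-2s}b_1\big](x/\varrho).$$
The functions $\chi b_0$ and $b_1$ are odd in $x_1$ and belong to $C_c^\infty(\R^n)$, so their fractional Laplacians are $O(|x_1|)$. Thus $(-\Delta)^sb\ge-C(1+C_1\varrho^{-2s})\varrho^{-1-2s}x_1$ in $\Sigma\cap B_\varrho$. Fixing $C_1$ large, we get
\begin{equation}\label{barrier}
\begin{gathered}
b\ge1\ \text{ in }\Sigma\setminus B_\varrho,\qquad b\ge0\ \text{ and }\ (-\Delta)^sb\ge-\tfrac12b\ \text{ in }\Sigma\cap B_\varrho,\\
b=C_1\varrho^{-1-2s}x_1\ \text{ in }B_{\varrho/2}.
\end{gathered}
\end{equation}
Also, $b$ is lower semicontinuous in $\overline\Sigma$ and vanishes on $\partial\Sigma$.

\smallskip
\emph{Step 2: the reflected function.} For $|\lambda|\le L$ let
$$v_\lambda(x):=u(\lambda e_1+x^*)-u(\lambda e_1+x).$$
Let $x\in\Sigma$ and $y:=\lambda e_1+x$. If $|x|\ge\varrho$, then $|y-z|^2=r^2+2ry_1+|y|^2\ge r^2+\varrho^2/2$. Hence $\dist(y,S)\ge c/\eps$ and, by Lemma \ref{L:bound},
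$$v_\lambda(x)\ge-u(y)\ge-\kappa,\qquad\text{where }\kappa:=C\eps^N|S|.$$
If instead $|x|<\varrho$ and $y\in\Oe$, then also $\lambda e_1+x^*\in\Oe$. Otherwise, moving from $y$ in the direction $-e_1$, we would leave $\Oe$ at a point of $B_{2\varrho}$ where $\nu\cdot e_1\le0$.

Put $\psi_\lambda:=v_\lambda+\kappa b$ and $\mu(\lambda):=\inf_{\overline\Sigma}\psi_\lambda\le0$. The function $\mu$ is continuous, because $u$ is uniformly continuous.

\smallskip
\emph{Step 3: $\mu\equiv0$.} Suppose $\mu=\mu(\lambda)<0$, and drop the index $\lambda$. The infimum is attained at some $x\in\Sigma\cap B_\varrho$, where $v(x)<0$. So $y:=\lambda e_1+x$ lies in $\Oe$, and by Step 2 so does its reflection. Subtracting the equations at these two points,
\begin{equation}\label{eqv}
(-\Delta)^sv(x)=(a-1)v(x),\qquad 0\le a\le pu(y)^{p-1}.
\end{equation}
Since $\psi$ is odd in $x_1$, we also have, for a constant $c'>0$,
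\begin{equation}\label{odd}
(-\Delta)^s\psi(x)=c'\mu\,x_1^{-2s}-c_{n,s}\int_\Sigma(\psi(t)-\mu)\Big(\frac1{|x-t|^N}-\frac1{|x-t^*|^N}\Big)dt<0.
\end{equation}
If $y\notin S$, then $a\le\frac12$, and \eqref{barrier} and \eqref{eqv} give $(-\Delta)^s\psi(x)\ge-\mu/2>0$. This contradicts \eqref{odd}, so $y\in S$. By \eqref{parab} this forces $\lambda<0$, and therefore $\mu(\lambda)=0$ for $\lambda\ge0$. It also gives $|y|^2\le2rL$, whence $x\in B_{\varrho/2}$. Now \eqref{barrier} and \eqref{eqv} yield
\begin{equation}\label{loss}
(-\Delta)^s\psi(x)\ge C\mu-C\kappa b(x)\ge C\mu-C\eps^{N+1+2s}|S|\,x_1.
\end{equation}

Next we bound the integral in \eqref{odd} from below. For $\zeta\in S'$ let $t:=(\zeta-\lambda e_1)^*$. Then $t_1\ge2L$ and
$$\psi(t)-\mu\ge v(t)=u(\zeta)-u(\lambda e_1+t)\ge\eta/2.$$
We have $|x-t^*|=|y-\zeta|\le2r$. By \eqref{parab}, also $|y-\zeta|^2\le4r(L+|\zeta_1|)\le8rt_1$. Since $|x-t^*|^2-|x-t|^2=4x_1t_1$, it follows that
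$$\frac1{|x-t|^N}-\frac1{|x-t^*|^N}\ge\frac{2Nx_1t_1}{|y-\zeta|^{N+2}}\ge\frac{c\,x_1}{r^{N+1}}\ge c\,\eps^{N+1}x_1.$$
So the integral is at least $c\,\eps^{N+1}|S'|x_1$. Combining this with \eqref{contra}, \eqref{odd} and \eqref{loss},
$$(cC_0-C)\,\eps^{N+1+2s}|S|\,x_1\le|\mu|\,(C-c'x_1^{-2s}).$$
Fix $C_0$ so that $cC_0-C\ge1$. The right-hand side must then be positive, so $x_1\ge c$, and consequently $|\mu|\ge c\,\eps^{N+1+2s}|S|$.

Thus the continuous function $\mu$ vanishes for $\lambda\ge0$ and omits the interval $(-c\,\eps^{N+1+2s}|S|,0)$. Hence it vanishes on $[-L,L]$. As $|S|\le C\eps^{-n}$, we conclude that
\begin{equation}\label{almost}
v_\lambda(x)\ge-C\eps^{1+4s}x_1\qquad\text{for }x\in\Sigma\cap B_{\varrho/2},\ |\lambda|\le L.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Suppose that the statement fails, with this $C_0$, for all $L_0$ and $\eps_0$. Then there are $L_j\to\infty$ and solutions $u_j$ satisfying \eqref{contra}, with $\eps_j\to0$ so fast that \eqref{almost} holds. A subsequence converges locally uniformly to a function $u$ with $u(0)\ge\eta$ and $u\le Cx_1^{-2s}$ in $\Sigma$. By \eqref{almost}, $u$ is nonincreasing in $x_1$. This contradicts Lemma \ref{L:mono}.
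\end{proof}

\begin{cor}\label{C:diam}
Suppose that a sequence of solutions has a concentration set $K$ which violates the first sentence of {\rm(ii)} in Theorem \ref{TH1}. Then the sets $S$ have bounded diameter.
\end{cor}

\begin{proof}
There are a closed ball containing $K$, with center $z_0$, and a point $q\in K$ on its boundary, such that either $q\in\Omega$ or $\nu(q)\cdot(q-z_0)>0$. Passing to a larger ball tangent at $q$, we may assume that $q$ is the only farthest point of $K$ from $z_0$.

Let $q_{\eps,z}$ be a farthest point of $\eps S$ from $z$. If $z$ is close to $z_0$ and $\eps$ is small, then $q_{\eps,z}$ is close to $q$. So Proposition \ref{P:mp} applies, with a fixed $\theta$, to the ball with center $z/\eps$ and the point $q_{\eps,z}/\eps$. Hence all of $S$, except for a fraction $C_0\eps^{2s}$, lies in a spherical cap of height $L_0$ and diameter $O(\eps^{-1/2})$, with vertex $q_{\eps,z}/\eps$. This cap must meet the one corresponding to $z_0$. Therefore $q_{\eps,z}\to q$, and the direction of the axis of the cap converges to that of $q-z$.

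Choose $z_1,\dots,z_n$ close to $z_0$ such that the vectors $q-z_i$ are linearly independent. The intersection of the $n$ corresponding caps lies in a ball $B_C(x_\eps)$, and $|S\setminus B_C(x_\eps)|\le nC_0\eps^{2s}|S|$. It follows first that $|S|\le C$, and then that $|S\setminus B_C(x_\eps)|\to0$. By \eqref{uS}, $u\le C\jp{x-x_\eps}^{-N}+o(1)$ uniformly, and the claim follows.
\end{proof}

\begin{lem}\label{L:far}
Let $u$ solve \eqref{EQe} with $\operatorname{diam}S\le C$, and let $x_0$ be a maximum point of $u$. Then $d(x_0)\ge c/\eps$.
\end{lem}

\begin{proof}
By \eqref{uS} and \eqref{ds}, $u\le C\jp{x-x_0}^{-N}d^s$. For a lower bound, fix $r_0>0$ such that $u\ge\frac12$ in $B_{4r_0}(x_0)$ and $\Oe$ has an interior tangent ball $B_{r_0}(z')$ at each $z\in\partial\Oe$. The function
$$\underline u(x):=t\,(r_0^2-|x-z'|^2)_+^s+\tfrac12\one_{B_{r_0}(x_0)}(x)$$
satisfies $A\underline u\le Ct-c\jp{z-x_0}^{-N}$ in $B_{r_0}(z')$, and $\underline u\le u$ elsewhere. Choosing $t$ so that this bound vanishes, we get $u\ge\underline u$. Hence the boundary value of $u/d^s$ at $z$ is comparable to $\jp{z-x_0}^{-N}$.

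The Pohozaev identity \cite[Theorem 1.1]{RS2} expresses $\int_{\partial\Oe}(u/d^s)^2\,x\cdot\nu$ as a linear combination of $\int u^2$ and $\int u^{p+1}$. These do not depend on the origin, so $\int_{\partial\Oe}(u/d^s)^2\nu=0$. Let $z_0\in\partial\Oe$ be closest to $x_0$. There is $\theta>0$, depending only on $\Omega$, such that $\nu\cdot\nu(z_0)\ge\frac12$ on $\partial\Oe\cap B_{2\theta/\eps}(z_0)$. If $d(x_0)\le\theta/\eps$, we split the integral between this ball and its complement, and find
$$0=\int_{\partial\Oe}(u/d^s)^2\,\nu\cdot\nu(z_0)\ge c\,d(x_0)^{n-1-2N}-C\eps^{2N+1-n}.$$
This gives the claim.
\end{proof}

\section{The Lyapunov--Schmidt reduction}\label{S:LS}

Fix $k\ge1$. For $\xi=(\xi_1,\dots,\xi_k)\in\Oe^k$ let
$$w_i:=w(\cdot-\xi_i),\qquad W:=\sum_iw_i,\qquad
\ell_1:=\min_{i\ne l}|\xi_i-\xi_l|,\qquad\ell_2:=\min_id(\xi_i),$$
with $\ell_1=\infty$ if $k=1$, and let $\ell:=\min\{\ell_1,\ell_2\}$. We only require $\ell$ to be large, so the points $\eps\xi_i$ may approach each other and $\partial\Omega$.

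Choose a radial function $0\le\chi_0\in C_c^\infty(B_1)$ with $\int\chi_0(\partial_1w)^2=1$. Let $Z$ be the vector with components $Z_{ij}:=(\chi_0\,\partial_jw)(\cdot-\xi_i)$, for $1\le i\le k$ and $1\le j\le n$.

\subsection{Linear theory}

\begin{lem}\label{L:lin}
Let $\ell$ be large and $\|v-W\|_\infty$ be small. If $\psi\in H^s(\R^n)\cap L^\infty(\R^n)$ and $\bc\in\R^{kn}$ satisfy
$$A\psi-pv_+^{p-1}\psi=f+\bc\cdot Z\quad\text{in }\Oe,$$
then
$$\|\psi\|_\infty+|\bc|\le C\Big(\|f\|_{L^\infty(\Oe)}+\Big|\int\psi Z\Big|+\|\psi\|_{L^\infty(\Oe^c)}\Big).$$
Given $f\in L^\infty(\Oe)$ and the value of $\int\psi Z$, there is a unique solution $(\psi,\bc)$ with $\psi\in H^s_0(\Oe)\cap L^\infty(\R^n)$.
\end{lem}

\begin{proof}
By perturbation it suffices to treat $v=W$. Suppose that, along a sequence with $\ell\to\infty$, the left-hand side of the estimate equals $1$ and the bracket tends to $0$. By interior regularity, a subsequence of $\psi(\xi_i+\cdot)$ converges locally uniformly to a bounded solution of
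$$(A-pw^{p-1})\bar\psi=\sum_j\bar c_{ij}\,\chi_0\,\partial_jw\quad\text{in }\R^n.$$
By comparison $|\bar\psi|\le C\jp x^{-N}$, so $\bar\psi\in L^2(\R^n)$. Testing with $\partial_jw$ gives $\bar c_{ij}=0$. The nondegeneracy of $w$ and the conditions $\int\bar\psi\chi_0\partial_jw=0$ then give $\bar\psi=0$. So $\bc\to0$ and $W^{p-1}\psi\to0$ uniformly. By \eqref{comp} with $\mu=0$ we get $\|\psi\|_\infty\to0$, a contradiction. Existence follows from the Fredholm alternative.
\end{proof}

\subsection{The nonlinear projected problem}
We consider the problem
\begin{equation}\label{proj}
Au=u_+^p+\bc\cdot Z\ \text{ in }\Oe,\qquad u\in H^s_0(\Oe),\qquad\int(u-W)Z=0.
\end{equation}

\begin{pro}\label{P:proj}
There is $\eta_0>0$ such that, for $\ell$ large, \eqref{proj} has a unique solution $(u_\xi,\bc(\xi))$ with $\|u_\xi-W\|_\infty\le\eta_0$. It is of class $C^1$ in $\xi$, and
\begin{equation}\label{size}
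\|u_\xi-W\|_\infty+|\bc(\xi)|\le C\ell^{-N},\qquad|u_\xi|\le CW\min\{1,d^s\}.
\end{equation}
If $\bc(\xi)=0$, then $u_\xi$ solves \eqref{EQe}. Conversely, if solutions $U_\eps$ satisfy \eqref{kpeak}, then for small $\eps$ we have $U_\eps(\eps\,\cdot)=u_\xi$ and $\bc(\xi)=0$, for some $\xi$ with $\xi_i=q_{i,\eps}/\eps+o(1)$.
\end{pro}

\begin{proof}
Let $\bar u\in H_0^s(\Oe)$ solve $A\bar u=\sum_iw_i^p$ in $\Oe$. The maximum principle gives $|W-\bar u|\le C\ell^{-N}$. For $u=\bar u+\psi$, problem \eqref{proj} becomes
$$A\psi-pW^{p-1}\psi=\Big[(\bar u+\psi)_+^p-\sum_iw_i^p-pW^{p-1}\psi\Big]+\bc\cdot Z,\qquad\int\psi Z=\int(W-\bar u)Z.$$
The bracket is $O(\ell^{-N})$ for $\psi=0$. Its Lipschitz constant in the ball $\|\psi\|_\infty\le2\eta_0$ is small when $\eta_0$ is small and $\ell$ is large. Lemma \ref{L:lin} and the contraction principle give existence, uniqueness and the first bound in \eqref{size}. The implicit function theorem gives the $C^1$ dependence in $L^\infty$, and then in $H^s$ by the equation. The second bound follows from \eqref{comp} and \eqref{ds}, because $u_+^{p-1}\le\frac12$ outside balls of fixed radius around the $\xi_i$. If $\bc=0$, then $u_\xi>0$ in $\Oe$ by the maximum principle.

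For the converse, let $u:=U_\eps(\eps\,\cdot)$ and $\xi_i':=q_{i,\eps}/\eps$. Since $u=0$ in $\Oe^c$, \eqref{kpeak} implies that $\ell\to\infty$ at $\xi'$. The map $\xi\mapsto\int(u-W)Z$ is $o(1)$ at $\xi'$, and its differential is close to the identity in a fixed small ball around $\xi'$. So it vanishes at some $\xi=\xi'+o(1)$, and we conclude by uniqueness.
\end{proof}

\subsection{Derivative estimates for a single peak}

\begin{pro}\label{P:C1}
Let $k=1$, and let $Q$ be the closure of an open set compactly contained in $\Omega$. For small $\eps$ there are invertible matrices $M_\eps(q)$, of class $C^1$ in $q\in Q$, such that $F_\eps(q):=M_\eps(q)\,\bc(q/\eps)$ satisfies
$$\eps^{-(n+4s+1)}F_\eps\to\frac{\gamma^2}2\nabla\cV\quad\text{in }C^1(Q).$$
\end{pro}

\begin{proof}
Write $\xi=q/\eps$, $u=u_\xi$, $\phi=u-W$ and $\rho=u_+^p$. Let $g$ be associated with $u$ as in Lemma \ref{L:g}.

\smallskip
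\emph{Step 1: an exact formula.} Define
$$F_\eps(q):=\int_{\Oe^c}g(z)P(z)\,dz,\qquad P(z):=\int_{\Oe}\rho(x)\nabla\Gamma(x-z)\,dx.$$
For $y\in\R^n$, the set $\{z\in\Oe^c:z+y\in\Oe\}$ has measure at most $C\eps^{1-n}|y|$ and lies in $\{d\le|y|\}$. So Fubini's theorem and \eqref{Gamma} give
\begin{equation}\label{layer}
\int_{\Oe^c}(1+d(z)^{-s})\int_{\Oe}|\nabla\Gamma(x-z)|\,dx\,dz\le C\eps^{1-n}\int|\nabla\Gamma(y)|\,(|y|+|y|^{1-s})\,dy\le C\eps^{1-n}.
\end{equation}
In particular the double integral defining $F_\eps$ converges absolutely.

For fixed $\eps$ we have $|\nabla u|=O(d^{s-1})$ by \cite[Theorem 1.4]{RS2}, so $u,\rho\in W^{1,1}(\R^n)$. Hence $\int\rho\nabla u=0$. Since $\Gamma$ is even, also $\int\rho\,\nabla(\Gamma*\rho)=0$. Differentiating $u=\Gamma*(\rho+\bc\cdot Z-g)$ in $\Oe$ and integrating against $\rho$, we obtain $F_\eps=M_\eps\bc$, where
$$(M_\eps)_{jl}=\int\rho\;\Gamma*\partial_jZ_{1l}\ \to\ \int w\,\partial_j(\chi_0\,\partial_lw)=-\delta_{jl}.$$

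\smallskip
\emph{Step 2: the derivative of $\phi$.} A dot denotes the derivative with respect to the $j$-th coordinate of $\xi$. In $\Oe$,
$$A\dot\phi-pu_+^{p-1}\dot\phi=p(u_+^{p-1}-W^{p-1})\dot W+\bc\cdot\dot Z+\dot\bc\cdot Z.$$
Moreover $\dot\phi=-\dot W$ in $\Oe^c$, and $\int\dot\phi Z=-\int\phi\dot Z$. By \eqref{size} we have $|\phi|\le C\min\{\eps^N,W\}$. So, by Lemma \ref{L:w},
$$|(u_+^{p-1}-W^{p-1})\dot W|\le CW^{p-2}|\phi|\,|\dot W|\le C\eps^N\jp{x-\xi}^{-1}.$$
Lemma \ref{L:lin} gives $\|\dot\phi\|_\infty+|\dot\bc|\le C\eps^N$. Then \eqref{comp} with $\mu=1$ gives $|\dot\phi|\le C\eps^N\jp{x-\xi}^{-1}$. The derivative of $\rho-W^p$ obeys the same bound. Writing $[f]:=|f|+|\nabla_qf|$ and recalling that $\nabla_q=\eps^{-1}\nabla_\xi$, we deduce that
\begin{equation}\label{L1}
\int_{\Oe}\big([u-W]+[\rho-W^p]\big)\le C\eps^{2s}|\log\eps|.
\end{equation}

\smallskip
\emph{Step 3: the main term.} Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $Q$, and let $\chi_\eps(x):=\chi(\eps x)$. Split $g=g_0+g_1$ and $P=P_0+P_1$, where $g_0$ and $P_0$ are the integrals defining $g$ and $P$ with $\chi_\eps u$ and $\chi_\eps\rho$ in place of $u$ and $\rho$. By \eqref{L1} and $\int w=\int w^p=m$, for $f\in\{u,\rho\}$ and every smooth $\varphi$ we have
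$$\Big\|\int\chi_\eps(x)f(x)\varphi(\eps x)\,dx-m\varphi(q)\Big\|_{C^1(Q)}\le o(1)\,\|\varphi\|_{C^2(\operatorname{supp}\chi)}.$$
Together with \eqref{Gamma}, this gives
\begin{equation}\label{g0}
\begin{aligned}
g_0(\zeta/\eps)&=\eps^N\big(\gamma|\zeta-q|^{-N}+o(1)\jp\zeta^{-N}\big),\\
P_0(\zeta/\eps)&=\eps^{N+1}\big(\gamma\nabla_q|\zeta-q|^{-N}+o(1)\jp\zeta^{-N-1}\big)
\end{aligned}
\end{equation}
in $C^1(Q)$, uniformly for $\zeta$ outside a neighborhood of $\operatorname{supp}\chi$. Since $2N+1-n=n+4s+1$,
$$\eps^{-(n+4s+1)}\int_{\Oe^c}g_0P_0\to\frac{\gamma^2}2\nabla\cV\quad\text{in }C^1(Q).$$

\smallskip
\emph{Step 4: the remainders.} By Step 2, $[(1-\chi_\eps)u]\le C\eps^N$ and $[(1-\chi_\eps)\rho]\le C\eps^{pN}$. In $\Oe\cap\{d<4\}$ we have $A((1-\chi_\eps)u)=\rho+g_0$, and there $[\rho+g_0]\le C\eps^N$ by \eqref{g0}. Applying \eqref{Cs} to $(1-\chi_\eps)u$ and to its derivatives in $q$, we get $[(1-\chi_\eps)u]\le C\eps^Nd^s$. Hence $[g_1]\le C\eps^Nd^{-s}$. By \eqref{dyadic} and \eqref{layer},
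$$\int_{\Oe^c}[g_1][P_0]\le C\eps^{n+4s+1+s},\qquad\int_{\Oe^c}[g][P_1]\le C\eps^{n+4s+1+(p-1)N}.$$
Both terms are negligible, and the proof is complete.
\end{proof}

\subsection{The variational reduction}
Let
$$J(\xi):=\frac12\int u_\xi\,Au_\xi-\frac1{p+1}\int(u_\xi)_+^{p+1}.$$
By \eqref{proj}, $\partial_{\xi_{ij}}J=\bc\cdot\int Z\,\partial_{\xi_{ij}}u_\xi$. Differentiating the orthogonality condition in \eqref{proj}, we find
\begin{equation}\label{gradJ}
\nabla J(\xi)=-\big(\mathrm{Id}+o(1)\big)\,\bc(\xi)\qquad\text{as }\ell\to\infty.
\end{equation}
So, for $\ell$ large, the critical points of $J$ are the zeros of $\bc$.

\begin{pro}\label{P:force}
Let $n\ge2$, $\cV_\eps(y):=\eps^{n+4s}\cV(\eps y)$ and $\Theta:=\ell_1^{-N-1}+\ell_2^{-N-2s-1}$. As $\ell\to\infty$, uniformly in $\eps$,
$$\nabla_{\xi_i}J(\xi)=\frac{\gamma^2}2\nabla\cV_\eps(\xi_i)-m\gamma\,\nabla_{\xi_i}\cE(\xi)+o(\Theta).$$
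\end{pro}

\begin{proof}
Let $u=u_\xi$, let $g$ be as in Lemma \ref{L:g}, and put $\mathcal N:=u_+^p-w_i^p-pw_i^{p-1}(u-w_i)$. We have $u=\Gamma*(u_+^p+\bc\cdot Z-g)$, $\nabla w_i=\Gamma*(pw_i^{p-1}\nabla w_i)$ and $\int w_i^p\nabla w_i=0$. Therefore
\begin{equation}\label{test}
\int(\bc\cdot Z)\nabla w_i=\int g\,\nabla w_i-\int\mathcal N\,\nabla w_i.
\end{equation}
The left-hand side is $\bc_i+o(|\bc|)$, where $\bc_i:=(\bc_{i1},\dots,\bc_{in})$.

\smallskip
\emph{Step 1: the interaction between peaks.} Let $T_l$ be the set of the points of $\R^n$ whose closest center is $\xi_l$. In $T_i$, \eqref{size} gives $|u-w_i|\le C\min\{\ell^{-N},w_i\}$, and so $|\mathcal N|\le Cw_i^{p-2}\min\{\ell^{-N},w_i\}^2$. Thus
$$\int_{T_i}|\mathcal N||\nabla w_i|\le C\ell^{-2N}\int_{B_\ell}\jp x^{-1-(p-1)N}dx+C\ell^{n-1-(p+1)N}=o(\ell^{n-1-2N})=o(\Theta),$$
where we used $n\ge2$. In $T_l$, with $l\ne i$, we have $|\mathcal N|\le Cw_l^p$ and $|\nabla w_i|\le C|\xi_i-\xi_l|^{-N-1}$. Moreover $\mathcal N(\xi_l+\cdot)\to w^p$ pointwise. By dominated convergence and Lemma \ref{L:w},
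$$\int_{T_l}\mathcal N\,\nabla w_i=-m\gamma\,\nabla_{\xi_i}|\xi_i-\xi_l|^{-N}+o(\Theta).$$

\smallskip
\emph{Step 2: the boundary term.} We claim that
\begin{equation}\label{gW}
g=W\big(1+o(1)+O(d^{-s})\big)\quad\text{in }\Oe^c.
\end{equation}
Let $z\in\Oe^c$. In the integral defining $g(z)$, the ball $B_{\sqrt\ell}(\xi_l)$ contributes $(1+o(1))\gamma|z-\xi_l|^{-N}=(1+o(1))w_l(z)$. Outside these balls we use $|u(y)|\le C\sum_lw_l(y)\min\{1,|y-z|^s\}$. The $l$-th term contributes $o(w_l(z))$ where $|y-z|\ge|z-\xi_l|/2$. In the remaining region it contributes at most
$$Cw_l(z)\int_{|y-z|\ge d(z)}|y-z|^{s-N}\,dy\le Cw_l(z)\,d(z)^{-s}.$$
This proves \eqref{gW}.

For $l\ne i$, we distinguish whether $|z-\xi_i|\ge|\xi_i-\xi_l|/2$ or not, and use \eqref{dyadic}:
$$\int_{\Oe^c}w_l|\nabla w_i|(1+d^{-s})\le C\ell_1^{-N-1}\ell_2^{-2s}+C\ell_1^{-N}\ell_2^{-1-2s}=o(\Theta).$$
Indeed $\ell_1^{-N}\ell_2^{-1-2s}\le\Theta\,\ell_2^{-2sN/(N+1)}$. By \eqref{gW}, \eqref{dyadic} and Lemma \ref{L:w}, we conclude that
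$$\int g\,\nabla w_i=\int_{\Oe^c}w_i\nabla w_i+o(\Theta)=-\frac{\gamma^2}2\nabla\cV_\eps(\xi_i)+o(\Theta).$$

Inserting the two steps in \eqref{test} gives first $\bc=O(\Theta)$, and then the expansion of $\bc_i$. The result follows from \eqref{gradJ}.
\end{proof}

\section{Proof of Theorems \ref{TH1} and \ref{TH2}}\label{S:12}

\begin{proof}[Proof of Theorem \ref{TH1}]
If the first sentence of (ii) holds, then $K$ is not a single point, since a single point lies on spheres with arbitrary normal. Let $q,q'\in K$ realize the diameter of $K$. The balls of radius $|q-q'|$ centered at these points show that both lie on $\partial\Omega$. In particular, (i) and (ii) exclude each other.

Suppose now that this sentence fails. By Corollary \ref{C:diam}, Lemma \ref{L:far} and \eqref{uS}, a maximum point $x_\eps$ of $u_\eps:=U_\eps(\eps\,\cdot)$ satisfies $d(x_\eps)\ge c/\eps$, and $u_\eps\le C\jp{x-x_\eps}^{-N}$. So $K=\{q\}$ with $q\in\Omega$. The functions $u_\eps(x_\eps+\cdot)$ are precompact in $L^\infty(\R^n)$. Every limit solves \eqref{EQw} and has its maximum at the origin, so it equals $w$ by Proposition \ref{P:uniq}. By Proposition \ref{P:proj}, $u_\eps=u_\xi$ with $\bc(\xi)=0$ and $q_\eps:=\eps\xi\to q$. Now \eqref{size} gives \eqref{one}, and Proposition \ref{P:C1} gives $\nabla\cV(q)=0$.
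\end{proof}

\begin{proof}[Proof of Theorem \ref{TH2}]
If $\Omega$ is star-shaped about the origin, then $x\cdot\nu\ge0$ on $\partial\Omega$. Take $\varphi\in C_c^\infty(\R^n)$ with $\nabla\varphi\cdot\nu=1$ on $\partial\Omega$. Then $\Phi=|x|^2+t\varphi$ satisfies \eqref{H} for small $t>0$.

Assume \eqref{H}. Adding a small multiple of $|x|^2$, we may suppose that $D^2\Phi\ge2t\,\mathrm{Id}$ for some $t>0$. Suppose that (ii) holds, and let $q$ maximize $\Phi$ on $K$. Then
$$\nabla\Phi(q)\cdot(x-q)+t|x-q|^2\le0\qquad\text{for }x\in K.$$
As $K\ne\{q\}$, we have $\nabla\Phi(q)\ne0$. So $K$ lies in the closed ball with center $q-\nabla\Phi(q)/2t$ whose boundary passes through $q$. By (ii), $q\in\partial\Omega$ and $\nabla\Phi(q)\cdot\nu(q)\le0$, against \eqref{H}. Hence (i) always holds.

Suppose next that the critical points of $\cV$ are nondegenerate. By Lemma \ref{L:V} they are finitely many. Choose $Q$ containing them in its interior. By Proposition \ref{P:C1}, for small $\eps$ the map $q\mapsto\bc(q/\eps)$ has exactly one zero near each of them and no other zero in $Q$, and $D\bc$ is invertible at these zeros. The zeros give distinct solutions. There are no further solutions for small $\eps$: by the proof of Theorem \ref{TH1}, any sequence of solutions has a subsequence of the form $u_\xi$, with $\bc(\xi)=0$ and $\eps\xi\in Q$.

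To prove nondegeneracy, let $\psi\in H_0^s(\Oe)$ solve $A\psi=pu_\xi^{p-1}\psi$ in $\Oe$ at one of these zeros. Then $\psi$ is bounded. The matrix $\int Z\,\nabla_\xi u_\xi$ is close to $-\mathrm{Id}$, so there is $a\in\R^n$ such that $\tilde\psi:=\psi-a\cdot\nabla_\xi u_\xi$ satisfies $\int\tilde\psi Z=0$. Differentiating \eqref{proj}, we get $(A-pu_\xi^{p-1})\tilde\psi=-(D\bc\,a)\cdot Z$. Lemma \ref{L:lin} gives $\tilde\psi=0$ and $D\bc\,a=0$. So $a=0$ and $\psi=0$.

Finally, if $\Omega$ is convex, then $D^2\cV>0$ and $\cV\to\infty$ at $\partial\Omega$ by Lemma \ref{L:V}. So $\cV$ has exactly one critical point, and it is nondegenerate.
\end{proof}

\section{Proof of Theorems \ref{TH3} and \ref{TH4}}\label{S:34}

In this section $n\ge2$. For $q\in\overline\Omega{}^k$ let $\sigma(q):=\min_{i\ne l}|q_i-q_l|$, and put $j_\eps(q):=(m\gamma)^{-1}\eps^{-N}J(q/\eps)$ where this is defined. For fixed $\tau,\Lambda>0$, Proposition \ref{P:force} gives
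\begin{equation}\label{j}
\nabla_{q_i}j_\eps(q)=\frac{c_{n,s}}2\,\eps^{2s}\nabla\cV(q_i)-\nabla_{q_i}\cE(q)+o(1)\qquad\text{as }\eps\to0,
\end{equation}
uniformly in the region where $\sigma(q)\ge\tau$ and $\eps^{2s}\delta(q_l)^{-(n+4s+1)}\le\Lambda$ for all $l$.

\begin{proof}[Proof of Theorem \ref{TH3}]
(a) By the uniform H\"older bound and $\int u_\eps^{p+1}\le C$, the set $S$ is covered by a bounded number of unit balls. Along a subsequence there are points $x_1,\dots,x_k\in S$, with diverging mutual distances, such that $S\subset\bigcup_iB_C(x_i)$. By \eqref{uS}, $u_\eps\le C\sum_i\jp{x-x_i}^{-N}$.

Along a further subsequence, each $u_\eps(x_i+\cdot)$ converges locally uniformly to a nontrivial function $v\ge0$ with $v\le C\jp x^{-N}$. It solves $Av=v^p$ either in $\R^n$, or in a half-space outside which it vanishes. By \cite{BDGQ}, when $f\in C^1$ every bounded, nonnegative, nontrivial solution of the Dirichlet problem for $(-\Delta)^sv=f(v)$ in a half-space increases in the inner normal direction. So the second case is impossible. By Proposition \ref{P:uniq}, $v$ is a translate of $w$, and \eqref{kpeak} follows.

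\smallskip
(b) By Proposition \ref{P:proj}, after changing the peaks by $o(\eps)$ we may assume that $\xi:=(q_{1,\eps},\dots,q_{k,\eps})/\eps$ is a critical point of $J$. We may also assume that $q_{i,\eps}\to q_i$. By Proposition \ref{P:force},
\begin{equation}\label{balance}
\tfrac12c_{n,s}\nabla\cV_\eps(\xi_i)=\nabla_{\xi_i}\cE(\xi)+o(\Theta).
\end{equation}
We claim that $\Theta\le C\eps^{N+1}$. If not, then $\eps^{N+1}=o(\Theta)$ along a subsequence. Sum \eqref{balance} over the indices $i$ that share a given limit $q_i=\bar q$. The interactions inside this group cancel, and the others are $O(\eps^{N+1})$. So the sum of the vectors $\nabla\cV_\eps(\xi_i)$ over the group is $o(\Theta)$.

If $\bar q\in\partial\Omega$, then by Lemma \ref{L:V} these vectors all point asymptotically in the direction $\nu(\bar q)$, and their lengths are comparable to $d(\xi_i)^{-N-2s-1}$. So $d(\xi_i)^{-N-2s-1}=o(\Theta)$. The same holds trivially if $\bar q\in\Omega$. Hence $\Theta=(1+o(1))\ell_1^{-N-1}$, and \eqref{balance} gives $\nabla\cE(\xi)=o(\ell_1^{-N-1})$.

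Now translate a point of a closest pair to the origin, and dilate by $1/\ell_1$. Along a subsequence, the points that remain bounded converge to a configuration of at least two distinct points, which is critical for the corresponding function $\cE$. This is impossible, because $\cE$ is positive and homogeneous of degree $-N$. The claim is proved.

Thus the $q_i$ are distinct and \eqref{j} applies. We get $\frac12c_{n,s}\eps^{2s}\nabla\cV(q_{i,\eps})\to\nabla_{q_i}\cE(q)$. By Lemma \ref{L:V}, $q$ is an equilibrium and \eqref{rate} holds.

\smallskip
(c) Let $q^0$ be a nondegenerate equilibrium. For $q_i^0\in\Omega$, put $q_i=y_i$ with $y_i$ near $q_i^0$. For $q_i^0\in\partial\Omega$, put
$$q_i=y_i-\Big(\frac{\beta\eps^{2s}}{\mu_i}\Big)^{1/(n+4s+1)}\nu(y_i),$$
with $y_i\in\partial\Omega$ near $q_i^0$ and $\mu_i$ near $\lambda_i$. By \eqref{j} and Lemma \ref{L:V}, $\nabla j_\eps(q)$ converges uniformly to the map
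$$(y,\mu)\mapsto\big(\mu_i\nu(y_i)-\nabla_{q_i}\cE(y)\big)_{i=1,\dots,k},$$
where the first term is absent for interior points. This map vanishes at $(q^0,\lambda)$. Its interior and tangential components form minus the gradient of the constrained function $\cE$, and do not depend on $\mu$. Its normal components are $\mu_i-\nabla_{q_i}\cE\cdot\nu$. So the zero is nondegenerate. By the Brouwer degree, $j_\eps$ has a critical point tending to $q^0$, and Proposition \ref{P:proj} gives the solution.
\end{proof}

For Theorem \ref{TH4} we need a topological lemma of the kind studied in \cite{DHP}. Let $X:=\overline\Omega$, and let $\cD_k:=\{q\in X^k:\sigma(q)=0\}$ be the fat diagonal. A triangulation of $X$ induces one of $X^k$ in which all the sets $\{q_i=q_l\}$ are subcomplexes.

\begin{lem}\label{L:top}
If $\Omega$ is not contractible and $k\ge2$, then $\cD_k$ is not a strong deformation retract of $X^k$.
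\end{lem}

\begin{proof}
Let $Y_2$ be the universal cover of $X^2$. Let $Y_k:=Y_2\times X^{k-2}$, and let $\cD_k'\subset Y_k$ be the preimage of $\cD_k$. A deformation would lift to $Y_k$. So it suffices to find a field for which $H_k:=H_*(Y_k,\cD'_k)$ is nonzero for every $k\ge2$.

Let $k=2$. If $G:=\pi_1(X)\ne1$, then the diagonal is a proper subgroup of $G\times G$. So $\cD_2'$ is disconnected and $H_2\ne0$. If $G=1$, then by the Hurewicz and Whitehead theorems $X$ has nontrivial reduced homology over some field. Then $\dim H_*(X^2)>\dim H_*(\cD_2)$, and again $H_2\ne0$.

Let $k\ge3$, and suppose that $H_{k-1}\ne0$ but $H_k=0$. The set $\cD_k'$ is the union of $\cD_{k-1}'\times X$ and of the graphs of the $k-1$ coordinate maps $Y_{k-1}\to X$. These graphs meet each other only inside $\cD_{k-1}'\times X$. By excision and the exact sequence of the triple $(Y_k,\cD_k',\cD'_{k-1}\times X)$, the graphs induce an isomorphism of graded spaces
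$$H_{k-1}^{\oplus(k-1)}\to H_*(Y_{k-1}\times X,\cD_{k-1}'\times X)=H_{k-1}\otimes H_*(X).$$
Comparing top degrees, $X$ has the homology of a point. The projection onto $Y_{k-1}$ then identifies the target with $H_{k-1}$, and the map becomes $(a_1,\dots,a_{k-1})\mapsto\sum_ia_i$. This is not injective, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TH4}]
A noncontractible domain has dimension $n\ge2$. Choose $\tau_0>0$ such that $\{\sigma<2\tau_0\}$ lies in a neighborhood of $\cD_k$ which strongly deformation retracts onto $\cD_k$. Choose $\tau>0$ with
\begin{equation}\label{tau}
(2\tau)^{-N}>k^2\tau_0^{-N}+1.
\end{equation}
For a large constant $\Lambda$, put
$$\delta_\eps:=(\eps^{2s}/\Lambda)^{1/(n+4s+1)},\qquad X_\eps:=\{x\in\Omega:\delta(x)\ge\delta_\eps\},\qquad\mathcal O_\eps:=\{q\in X_\eps^k:\sigma(q)\ge\tau\}.$$
By \eqref{j} and Lemma \ref{L:V}, we can fix $\Lambda$ so that, for small $\eps$,
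\begin{equation}\label{inward}
-\nabla_{q_i}j_\eps(q)\cdot\nabla\delta(q_i)>0\qquad\text{if }q\in\mathcal O_\eps\text{ and }\delta(q_i)=\delta_\eps.
\end{equation}

We claim that the oscillation of $j_\eps+\cE$ on $\mathcal O_\eps$ tends to $0$. By \eqref{j}, its gradient tends to $0$ locally uniformly in the connected open set $\Omega^k\setminus\cD_k$. So its oscillation tends to $0$ on compact subsets. The gradient is also bounded on $\{q\in X_\eps^k:\sigma(q)\ge\tau/2\}$. For any small $t>0$, pushing along the inner normals joins each point of $\mathcal O_\eps$, within this last set and by a path of length at most $kt$, to a compact subset that depends on $t$ but not on $\eps$. The claim follows.

Suppose that $\eps$ is small and $j_\eps$ has no critical point in $\mathcal O_\eps$. Approximate $-\nabla j_\eps$ on this compact set by a smooth field along which $j_\eps$ strictly decreases and which points inward as in \eqref{inward}. Multiply this field by a cutoff function of $\sigma$, equal to $0$ for $\sigma\le3\tau/2$ and to $1$ for $\sigma\ge2\tau$. We obtain a semiflow on $X_\eps^k$ that fixes the fat diagonal.

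Every trajectory meets $\{\sigma\le2\tau\}$ within a common finite time. Afterwards it stays in $\{\sigma<\tau_0\}$. Indeed, going from $\sigma=2\tau$ to $\sigma=\tau_0$ would increase $j_\eps$, by the claim and \eqref{tau}. Now $X_\eps$ is homeomorphic to $X$ through a map that moves points by $o(1)$. So the semiflow, followed by the retraction of the neighborhood, gives a strong deformation retraction of $X^k$ onto $\cD_k$. This contradicts Lemma \ref{L:top}.

Hence $j_\eps$ has a critical point in $\mathcal O_\eps$ for all small $\eps$. By \eqref{gradJ} and Proposition \ref{P:proj}, it gives a solution with $k$ peaks.
\end{proof}

\appendix

\section{The positive solutions in the whole space}

The uniqueness theorem of \cite{FL,FLS} concerns the solutions of \eqref{EQw} with Morse index one. For $n=1$ and certain ranges of $s$ and $p$, this restriction was removed in \cite{AT,FW2,JZZ}. We prove the statement that we need by sliding a dilation of one solution against another.

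\begin{pro}\label{P:uniq}
Every solution of \eqref{EQw} is a translate of $w$.
\end{pro}

\begin{proof}
Let $u$ and $v$ be radial solutions. For $\lambda\ge1$ put $u_\lambda:=u(\lambda\,\cdot)$ and
$$f_\lambda:=\Big(\frac{u_\lambda}v\Big)^{p-1},\qquad
\bar f_\lambda(r):=\frac{\int_{B_r}u_\lambda^pv}{\int_{B_r}u_\lambda v^p},\qquad
D_\lambda(r):=(1+r^{-2})\big(\bar f_\lambda(r)-f_\lambda(r)\big).$$
The number $\bar f_\lambda(r)$ is a weighted average of $f_\lambda$ over $B_r$, so $\bar f_\lambda'$ has the sign of $-D_\lambda$. By smoothness and Lemma \ref{L:w}, $D_\lambda(r)$ extends continuously to $(\lambda,r)\in[1,\infty)\times[0,\infty]$, with $D_\lambda(0)=-f_\lambda''(0)/(n+2)$.

We will show that $D_\lambda>0$ on $[0,\infty]$ for large $\lambda$, and that $D_\lambda\ge0$ implies $D_\lambda>0$ when $\lambda>1$. By continuity it follows that $D_1\ge0$, so $\bar f_1$ is nonincreasing. Exchanging $u$ and $v$, also $1/\bar f_1$ is nonincreasing. Hence $u/v$ is constant, and the equation gives $u=v$.

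\smallskip
\emph{Step 1: large $\lambda$.} For $x_1>0$, with $y^*$ as in Section \ref{S:mp},
$$-\partial_1u(x)=\int_{\{y_1>0\}}\big(\Gamma(x-y)-\Gamma(x-y^*)\big)\,|\partial_1u^p(y)|\,dy.$$
Since $\Gamma'<0$, for every $T\ge1$ there is $c_T>0$ such that $-u'(r)\ge c_Tr$ on $[0,T]$.

For $r\ge T/\lambda$ we have
$$\bar f_\lambda(r)\ge\frac{v(1)\int_{B_1}u^p}{v(0)^p\int u}>0,\qquad
\frac{u_\lambda(r)}{v(r)}\le C\Big(\frac{1+r}{1+\lambda r}\Big)^N\le C\Big(\frac1T+\frac1\lambda\Big)^N.$$
So $D_\lambda>0$ on $[T/\lambda,\infty]$ if $T$ is fixed large and $\lambda\ge T$. On $[0,T/\lambda]$ we have $(\log(u_\lambda/v))'\le-(c\,c_T\lambda^2-C)r$. For large $\lambda$, this gives $D_\lambda>0$ there as well.

\smallskip
\emph{Step 2: no touching for $\lambda>1$.} Suppose that $\lambda>1$, $D_\lambda\ge0$ and $D_\lambda(r_0)=0$ for some $r_0\in[0,\infty]$. Let $V$ be the multiple of $u_\lambda$ such that $V/v=1$ at $r_0$. Then
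$$(-\Delta)^sV+aV=bV^p,\qquad\text{with }a=\lambda^{2s}>1\text{ and }b>0.$$
Setting $\Psi(t):=(b-1)t^p-(a-1)t$, we can write this as
\begin{equation}\label{Psi}
(-\Delta)^sV=V^p-V+\Psi(V).
\end{equation}
Since $a>1$, if $\Psi(t_0)\ge0$ for some $t_0>0$, then $\Psi'>0$ on $[t_0,\infty)$.

Write $B:=B_{r_0}$. As $\bar f_\lambda$ is nonincreasing and $f_\lambda\le\bar f_\lambda$, with equality at $r_0$, we have $V\le v$ outside $B$, and
\begin{equation}\label{major}
\int_{B_r}Vv\,(V^{p-1}-v^{p-1})\ge0\quad\text{for }r\le r_0,\text{ with equality for }r=r_0.
\end{equation}
The integrand equals $\omega\,(V-v)$, where $\omega:=(p-1)\int_0^1Vv\,(tV+(1-t)v)^{p-2}dt$. Since $p>1$, this expression increases in both $V$ and $v$, so $\omega$ is radially decreasing. By \eqref{major}, $\int_{B\setminus B_r}\omega(V-v)\le0$ for every $r$. Applying the layer cake formula to $\varphi/\omega$, we obtain
\begin{equation}\label{cheb}
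\int_B(V-v)\varphi\le0\quad\text{for every radially nondecreasing }\varphi\ge0,
\end{equation}
provided that the integral converges absolutely.

\smallskip
\emph{Case $r_0=\infty$.} By Lemma \ref{L:w} and scaling, $V/v\to\int V/(a\int v)$ at infinity. By \eqref{cheb} this limit is at most $1/a<1$, a contradiction.

\smallskip
\emph{Case $0<r_0<\infty$.} The function $\bar f_\lambda-f_\lambda\ge0$ vanishes at $r_0$, so $f_\lambda'(r_0)=\bar f_\lambda'(r_0)=0$. Hence $V-v$ vanishes to second order on $\partial B$, and the integrals below that involve $V-v$ converge absolutely. For $x\in B$ put
$$h(x):=c_{n,s}\int_{\R^n\setminus B}\frac{(v-V)(y)}{|x-y|^N}\,dy,\qquad
\varphi_1(x):=c_{n,s}\int_{\R^n\setminus B}\frac{v(y)}{|x-y|^N}\,dy,$$
and let $\varphi_2(x)$ be the mean of $c_{n,s}|x-y|^{-N}$ over $y\in\partial B$. Since $\Delta|x|^{-N}>0$ for $x\ne0$, these nonnegative radial functions are subharmonic in $B$. So they are radially nondecreasing, and $h$ extends continuously to $\partial B$. By \eqref{Psi} and \eqref{cheb},
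$$\Psi(V(r_0))=(-\Delta)^s(V-v)(r_0)=h(r_0)+\int_B(v-V)\varphi_2\ge h(r_0)\ge0.$$
Therefore $\Psi(V)>\Psi(V(r_0))\ge h$ in $B$. On the other hand, by \eqref{Psi}, the equality in \eqref{major}, and \eqref{cheb},
$$\int_Bv\,\Psi(V)=\int_B\big(v(-\Delta)^sV-V(-\Delta)^sv\big)=\int_B(V-v)\varphi_1+\int_Bvh\le\int_Bvh.$$
In the second equality the contribution of $B\times B$ cancels by antisymmetry. This is a contradiction.

\smallskip
\emph{Case $r_0=0$.} Now $0\le v-V=O(|x|^4)$, and $\Psi(V(0))=(-\Delta)^s(V-v)(0)\ge0$. So $\Psi'(V(0))>0$. We subtract the equation of $v$ from \eqref{Psi}, take the Laplacian at the origin, and integrate by parts. This gives
$$0\le c_{n,s}\int(v-V)(y)\,\Delta|y|^{-N}\,dy=\Delta(-\Delta)^s(V-v)(0)=\Psi'(V(0))\,\Delta V(0).$$
But $\Delta V(0)<0$ by Step 1, and this contradiction completes the proof.
\end{proof}

\end{document}
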